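\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[noend,ruled]{algorithm2e}
\usepackage{etoolbox}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bA}{{\mathfrak A}}
\newcommand{\bB}{{\mathfrak B}}
\newcommand{\bD}{{\mathfrak D}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\clo}{\langle \bA \rangle}
\newcommand{\sh}[1]{\widehat{#1}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\VCSP}{VCSP}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\Opt}{Opt}
\DeclareMathOperator{\Feas}{Feas}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\OIT}{OIT}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Lab}{Lab}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\LP}{LP}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
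\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newproof{proof}{Proof}
\AtEndEnvironment{proof}{\qed}

\begin{document}

\begin{frontmatter}

\title{Complexity Dichotomies for Oligomorphic Valued Constraint Satisfaction Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the valued constraint satisfaction problem (VCSP) of an arbitrary valued structure with a finite signature and an oligomorphic automorphism group. We prove that either the structure pp-constructs $K_3$, so that its VCSP is NP-hard, or its VCSP is polynomial-time Turing equivalent to the classical CSP of a relational structure preserved by the same group. Hence the dichotomy for temporal VCSPs extends to every oligomorphic group for which the tractability conjecture for CSPs is known. This answers a question of Bodirsky, Bonnet, and Semani\v{s}inov\'a about the random graph, and shows that the dichotomy conjecture for VCSPs is equivalent to the Bodirsky--Pinsker conjecture. For finite-valued structures we obtain an unconditional dichotomy, P or NP-hard, for all oligomorphic groups. In particular, under bag semantics the resilience problem of every union of conjunctive queries is in P or NP-complete.
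\end{abstract}

\end{frontmatter}

\section{Introduction}

In a \emph{valued constraint satisfaction problem (VCSP)} one has to minimise a sum of cost functions, each applied to a few variables. The admissible cost functions form a fixed \emph{valued structure} $\bA$, and the aim is to determine the complexity of $\VCSP(\bA)$ from $\bA$. If all costs are $0$ or $\infty$, only feasibility matters and we have a classical \emph{constraint satisfaction problem (CSP)}. At the other extreme are the \emph{finite-valued} structures, in which the cost $\infty$ does not occur.

Over finite domains the complexity of every VCSP is known. Thapper and \v{Z}ivn\'y~\cite{TZ16} classified the finite-valued structures. Kolmogorov, Krokhin, and Rol\'inek~\cite{KKR} proved that a VCSP which escapes the hardness condition of Kozik and Ochremiak~\cite{KO} can be solved by linear programming with the help of an algorithm for a CSP. The CSP dichotomy of Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk} supplies that algorithm.

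Problems such as feedback arc set, correlation clustering, or the resilience of database queries call for infinite domains. Their valued structures still have an \emph{oligomorphic} automorphism group. Bodirsky, Semani\v{s}inov\'a, and Lutz~\cite{BSL} showed that the VCSP of such a structure is NP-hard if the structure \emph{pp-constructs} $K_3$. They conjectured that it is in P otherwise, provided that the group is the automorphism group of a reduct of a finitely bounded homogeneous structure~\cite[Conjecture~9.3]{BSL}. For CSPs this is the tractability conjecture of Bodirsky and Pinsker (see~\cite{BPP,Book}), which is open but has been verified for many groups. Bodirsky, Bonnet, and Semani\v{s}inov\'a~\cite{BBS} proved the valued conjecture for \emph{temporal} valued structures, which are those preserved by $\Aut(\Q;<)$, and asked whether it also holds for the automorphism group of the random graph.

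We prove a theorem that applies to all oligomorphic groups at once. Let $\bA$ be a valued structure with a finite signature and an oligomorphic automorphism group. \emph{If $\bA$ does not pp-construct $K_3$, then $\VCSP(\bA)$ is polynomial-time Turing equivalent to the CSP of finitely many crisp relations that are pp-expressible in $\bA$} (Theorem~\ref{thm:main}). No homogeneity, finite boundedness, or Ramsey property is assumed. The theorem and its algorithm have the following consequences.
\begin{itemize}
\item Whenever the tractability conjecture holds for the CSPs of an oligomorphic group, it holds for its VCSPs. The conjecture from~\cite{BSL} is thus equivalent to the Bodirsky--Pinsker conjecture (Corollary~\ref{cor:transfer}).
\item The P versus NP-complete dichotomy from~\cite{BBS} holds not only over $(\Q;<)$, but also over the random graph and all other homogeneous graphs, the random tournament, the random partial order, the binary branching C-relation, and unary structures (Corollary~\ref{cor:concrete}).
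\item The VCSP of \emph{every} finite-valued structure with a finite signature and an oligomorphic automorphism group is in P or NP-hard (Corollary~\ref{cor:finite-valued}). The corresponding statement for CSPs is false unless P${}={}$NP~\cite{GJKMP}.
\item Under bag semantics, the resilience problem of every union of conjunctive queries is in P or NP-complete (Corollary~\ref{cor:resilience}).
\end{itemize}

The proof does not use fractional polymorphisms. We fix an instance and consider the minimal sets of feasible assignments that can be singled out by finite costs; we call them \emph{cells}. Unless $\bA$ pp-constructs $K_3$, cells have a Helly property: requirements that can be met in pairs can be met simultaneously. Over a finite domain, such a property makes linear programming exact. The obstacle over an infinite domain is that the relation ``$x$ and $y$ lie in the same cell'' need not be expressible. We get around it by passing to a finite cover of a gadget, on which a $p$-group acts, and then finding a fixed point of this action.

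\subsection{Related work}

The closest results are the reduction for finite domains in~\cite{KKR} and the temporal dichotomy in~\cite{BBS}. It is observed in~\cite{BBS} that the complexity of a temporal VCSP depends only on the crisp relations that it can express; Theorem~\ref{thm:main} gives a general reason for this. That article also lists the fractional polymorphisms responsible for tractability, which we do not reprove. For resilience under bag semantics, dichotomies were known for self-join-free conjunctive queries~\cite{MG}, for unions of incidence-acyclic queries~\cite{BSL}, and, most recently, for unions of queries over a single binary relation~\cite{BS26}. The general case is stated as open in~\cite{BS26}.

Several of our steps adapt known ideas. Feasible assignments are used as constant maps in the block-finite languages of~\cite{KKR}. The Helly property is the relational counterpart of a majority operation~\cite{BakerPixley}, and its use for extending partial solutions is classical~\cite{JCC}. Lemma~\ref{lem:oit} approximates a partition by an invariant equivalence relation, in the spirit of~\cite{MP}. Proposition~\ref{prop:fixed} is modelled on the facts that a majority operation yields congruence distributivity~\cite{Jonsson} and, in finite algebras, cyclic operations of large prime arity~\cite{BKMMN}. The covers in Section~\ref{sect:covers} are iterated homology covers, which go back to Gasch\"utz; see~\cite{AS,AGS} for related uses of these covers and their edge cuts. Extracting a solution from the supports of optimal Sherali--Adams solutions is an idea of Thapper and \v{Z}ivn\'y~\cite{TZ17}.

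\subsection{Outline}

Section~\ref{sect:prelims} fixes the terminology. In Section~\ref{sect:facts} we prove a hardness criterion and introduce cells. Section~\ref{sect:helly} establishes the Helly property. Section~\ref{sect:main} presents the algorithm, the main theorem, and the resulting classifications, and Section~\ref{sect:future} lists open questions.

\section{Preliminaries}\label{sect:prelims}

Our terminology follows~\cite{BBS,BSL}. We write $[k]$ for $\{1,\dots,k\}$. All domains are countable. The coordinates of a relation may be indexed by any non-empty finite set. A relation $R\subseteq Y_1\times\dots\times Y_k$ is \emph{subdirect} in this product if its projection to the $i$-th coordinate is $Y_i$ for every $i$.

\subsection{Valued structures and their VCSPs}

A \emph{valued relation} of arity $k$ over $A$ is a function $R\colon A^k\to\Q\cup\{\infty\}$. If its values lie in $\{0,\infty\}$, it is called \emph{crisp} and is identified with the set of tuples of value $0$. We denote by $\Feas(R)$ the set of tuples of finite value, and by $\Opt(R)$ the set of tuples in $\Feas(R)$ of minimum value. A \emph{valued structure} $\bA$ is a set $A$ with a family of valued relations, indexed by the \emph{signature}. It is \emph{finite-valued} if none of them takes the value $\infty$, and \emph{relational} if all of them are crisp.

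Let the signature be finite. An input of $\VCSP(\bA)$ consists of $u\in\Q$ and a finite sum $\phi(x_1,\dots,x_n)$. Each summand is a valued relation of $\bA$, the crisp equality relation, or the empty unary relation, applied to some of the variables. The question is whether $\phi(x)\le u$ for some $x\in A^n$. For relational $\bA$ this is essentially $\CSP(\bA)$, the satisfiability problem for conjunctions of atomic formulas.

\subsection{Automorphisms}

The group $\Aut(\bA)$ consists of the permutations of $A$ that leave the values of all valued relations unchanged. It is \emph{oligomorphic} if it has finitely many orbits on $A^k$ for every $k$; we then also call $\bA$ oligomorphic. A countable relational structure has a homomorphism to an oligomorphic relational structure as soon as all its finite substructures do~\cite[Lemma~4.1.7]{Book}. We refer to this fact as \emph{compactness}.

A relational structure $\bB$ with a finite signature is \emph{homogeneous} if isomorphisms between its finite substructures extend to automorphisms; it is then oligomorphic. It is \emph{finitely bounded} if the finite structures that embed into it are the finite models of a universal sentence. If $\bB$ has both properties, $\bA$ has a finite signature, and $\Aut(\bB)\subseteq\Aut(\bA)$, then $\VCSP(\bA)$ is in NP~\cite[Theorem~3.4]{BSL}.

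\subsection{Expressive power}

Let $\clo$ be the least set of valued relations that contains those of $\bA$, equality, and the empty relation, and is closed under the following operations: forming sums, with arbitrary variables in the summands; minimising over variables; adding a rational constant; multiplying by a non-negative rational; and applying $\Feas$ or $\Opt$. Its members are called \emph{pp-expressible} in $\bA$. The crisp members of $\clo$ are closed under \emph{pp-definitions}, that is, definitions by existentially quantified conjunctions of atomic formulas.

Every member of $\clo$ is preserved by $\Aut(\bA)$. So if $\bA$ is oligomorphic, then each member takes finitely many values, and $\clo$ has finitely many crisp members of each arity.

\begin{definition}
Let $\bA$ be an oligomorphic valued structure with a finite signature, and let $r\ge2$ be least such that all its arities are at most $r$. Then $\bA^\circ$ denotes the relational structure on $A$ whose relations are the finitely many crisp members of $\clo$ with arity in $[r]$.
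\end{definition}

\subsection{Pp-constructions}

A \emph{pp-power} of $\bA$ is a valued structure on some power $A^n$ whose valued relations belong to $\clo$ when read as valued relations over $A$. We say that $\bA$ \emph{pp-constructs} the structures that are fractionally homomorphically equivalent to a pp-power of $\bA$~\cite{BSL}. The only case of this equivalence that we need is ordinary homomorphic equivalence of relational structures. For oligomorphic relational structures, the notion agrees with the pp-constructions of~\cite{wonderland}; see~\cite{BBS}.

Let $K_L$ be the complete graph on $L$ vertices, and let $\OIT$ be the relation $\{(1,0,0),(0,1,0),(0,0,1)\}$. We use the following known facts.

\begin{lemma}\label{lem:known}
Let $\bA$ be an oligomorphic valued structure with a finite signature.
\begin{enumerate}
\item $\CSP(\bA^\circ)$ reduces to $\VCSP(\bA)$ in polynomial time~\cite[Lemma~4.6]{BSL}.
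\item If $\bA$ pp-constructs $K_3$, then $\VCSP(\bA)$ is NP-hard~\cite[Corollary~5.13]{BSL}.
\item Pp-constructability is transitive~\cite[Lemma~5.14]{BSL}.
\item The structures $(\{0,1\};\OIT)$ and $K_L$, for $L\ge3$, pp-construct each other (see~\cite{wonderland,Book}).
\end{enumerate}
\end{lemma}

\section{General facts}\label{sect:facts}

\subsection{A hardness criterion}

Our first lemma concerns a relation that looks like $\OIT$ after each coordinate has been split into two parts. We do not assume that lying in the same part is a pp-definable relation.

\begin{lemma}\label{lem:oit}
Let $\bB$ be an oligomorphic relational structure. For $i\in[3]$, let $P_i$ and $O_i$ be disjoint non-empty subsets of $B$. Let $R$ be the union of three relations that are subdirect in
\[P_1\times O_2\times O_3,\qquad O_1\times P_2\times O_3,\qquad O_1\times O_2\times P_3,\]
respectively. If $R,O_1,O_2,O_3$ are pp-definable in $\bB$, then $\bB$ pp-constructs~$K_3$.
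\end{lemma}

\begin{proof}
The set $Y_i:=P_i\cup O_i$ is a projection of $R$ and hence pp-definable. By oligomorphicity, the transitive closure of a pp-definable reflexive binary relation on $Y_i$ is a finite power of it, and so is pp-definable. Therefore there is a largest pp-definable equivalence relation $\theta_i$ on $Y_i$ each of whose classes lies in $P_i$ or in $O_i$. Call a relation on the quotients $Y_i/\theta_i$ \emph{definable} if its preimage is pp-definable in $\bB$. Definable relations are closed under pp-definitions, and the image $\bar R$ of $R$ is definable.

For a cyclic shift $(i,j,k)$ of $(1,2,3)$, let
\[T_{ij}:=\{(x_i,x_j)\mid x\in R,\ x_k\in O_k\}\subseteq (P_i\times O_j)\cup(O_i\times P_j).\]
This relation is pp-definable and subdirect in $Y_i\times Y_j$. Relate two elements of $Y_i$ if they have $\theta_j$-equivalent $T_{ij}$-neighbours. This relation is pp-definable, reflexive, and symmetric, and it does not connect $P_i$ with $O_i$. Hence it is contained in $\theta_i$. The same holds with $i$ and $j$ exchanged, so $T_{ij}$ induces a definable bijection $t_{ij}\colon Y_i/\theta_i\to Y_j/\theta_j$.

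Put $P:=P_1/\theta_1$, $O:=O_1/\theta_1$, and $\sigma:=t_{31}t_{23}t_{12}$. Then $\sigma$ is a definable permutation of $P\cup O$ that exchanges $P$ and $O$. Consider the definable relation
\[Q:=\{(y_1,y_2,y_3)\mid (y_1,\ t_{12}y_2,\ t_{23}t_{12}y_3)\in\bar R\}.\]
If $x\in R$ and $x_1\in P_1$, then $(x_1,x_2)\in T_{12}$ and $(x_3,x_1)\in T_{31}$. Arguing likewise for the other two parts of $R$ gives
\[Q=\{(y,y,\sigma^{-1}y)\mid y\in P\}\cup\{(y,y,y)\mid y\in O\}\cup\{(\sigma y,y,y)\mid y\in P\}.\]
There are finitely many definable binary relations, so $\sigma$ has finite order. Let $L$ be the least length of a cycle of $\sigma$; it is even. We restrict all relations to the definable set $\{y\mid\sigma^Ly=y\}$, which is the union of the cycles of length $L$.

If $L=2$, then $Q(z_1,\sigma z_2,z_3)$ defines the set of triples $(y,\sigma y,\sigma y)$, $(\sigma y,y,\sigma y)$, and $(\sigma y,\sigma y,y)$ with $y\in P$. This is a disjoint union of copies of $\OIT$.

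Suppose that $L\ge4$. The formula $\exists z\,Q(y',y,z)$ defines the relation $E_P$ consisting of all pairs $(y,y)$ and of the pairs $(y,\sigma y)$ with $y\in P$. The formula $E_P(\sigma y,\sigma y')$ defines the analogous relation $E_O$. Then
\[E:=(E_P\circ E_O)\cap(E_O\circ E_P)\]
consists of all pairs $(y,y)$ and $(y,\sigma y)$, because a pair $(y,\sigma^2y)$ lies in only one of the two compositions. The composition of $\sigma$ with $L-2$ copies of $E$ relates $y$ precisely to $\sigma y,\dots,\sigma^{L-1}y$. It is a disjoint union of copies of $K_L$.

In both cases the set $B$, equipped with the preimage of the relation obtained, is homomorphically equivalent to $(\{0,1\};\OIT)$ or to $K_L$. The statement follows from Lemma~\ref{lem:known}.
\end{proof}

\subsection{Exposed relations and cells}\label{sect:cells}

Let $\bA$ be an oligomorphic valued structure, and let $\Omega\subseteq A^n$ be a non-empty crisp member of $\clo$. We regard $\Omega$ as a new domain. Later it will be a set of feasible assignments of an instance.

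\begin{definition}
A function $\Phi\colon\Omega^U\to\Q\cup\{\infty\}$ is \emph{reflexive} if its extension by $\infty$ to $(A^n)^U$ lies in $\clo$ and $\Phi(x,\dots,x)<\infty$ for all $x\in\Omega$. A relation over $\Omega$ is \emph{exposed} if it equals $\Opt(\Phi)$ for a reflexive $\Phi$. A \emph{separable cost} on $\Omega^U$ is a function $x\mapsto\sum_{u\in U}\psi_u(x_u)$ where each $\psi_u$ is unary and reflexive.
\end{definition}

Exposed relations are non-empty, and separable costs are finite everywhere. The set $\Omega$ is exposed, and so is every equivalence relation on $\Omega$ that lies in $\clo$.

\begin{lemma}\label{lem:exposed}
Every non-empty relation that is pp-definable over $\Omega$ from exposed relations is exposed. If $X$ is exposed and $c$ is a separable cost, then the set of minimisers of $c$ in $X$ is exposed.
\end{lemma}

\begin{proof}
Reflexive functions are closed under sums, with arbitrary variables in the summands, and under minimising over variables. A satisfiable conjunction of relations $\Opt(\Phi_j)$ defines $\Opt$ of the corresponding sum of the $\Phi_j$. A projection of $\Opt(\Phi)$ is $\Opt$ of the function obtained by minimising $\Phi$ over the removed variables. This proves the first statement. If $X=\Opt(\Phi)$, then the minimisers of $c$ in $X$ form the set $\Opt(M\Phi+c)$ for large $M$, because $\Phi$ and $c$ take finitely many values.
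\end{proof}

\begin{definition}
A \emph{cell} of $\Omega$ is an inclusion-minimal exposed subset of $\Omega$. The set of cells is denoted by $\cC(\Omega)$, or just $\cC$. The \emph{shadow} of an exposed relation $X\subseteq\Omega^U$ is
\[\sh X:=\Big\{\tau\in\cC^U \ \Big|\ X\cap\prod_{u\in U}\tau_u\ne\emptyset\Big\}.\]
\end{definition}

The set $\cC$ is finite, and every exposed subset of $\Omega$ contains a cell. By Lemma~\ref{lem:exposed}, an exposed set that meets a cell contains it; in particular, distinct cells are disjoint. By the same lemma, unary reflexive functions are constant on cells. We may therefore evaluate separable costs on tuples of cells. The cells need not cover $\Omega$.

\begin{example}
If $\bA$ is relational, then $\Omega$ is the only cell. If $A=\{0,1\}$ and $\clo$ contains the functions $x$ and $1-x$, then the cells are the one-element subsets of $\Omega$.
\end{example}

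Let $X$ and $Y$ be relations whose index sets have exactly one element in common. \emph{Gluing} them yields the relation $X\bowtie Y$ of all tuples, indexed by the union of the two index sets, whose restrictions lie in $X$ and $Y$.

\begin{lemma}\label{lem:shadow}
Let $X\subseteq\Omega^U$ be exposed.
\begin{enumerate}
\item For every $x\in X$ there is $\tau\in\sh X$ such that $x_u\in\tau_u$ whenever $x_u$ lies in a cell. In particular, $\sh X\neq\emptyset$, and taking shadows commutes with projections.
\item For every $\tau\in\sh X$, the relation $X\cap\prod_u\tau_u$ is subdirect in $\prod_u\tau_u$.
\item If $X'$ is the set of minimisers of a separable cost $c$ in $X$, then $\sh{X'}$ is the set of minimisers of $c$ in $\sh X$.
\item If $Y\subseteq\Omega^V$ is exposed, $|U\cap V|=1$, and $\sh X\bowtie\sh Y\ne\emptyset$, then $X\bowtie Y$ is exposed and has the shadow $\sh X\bowtie\sh Y$.
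\end{enumerate}
\end{lemma}

\begin{proof}
For item 1, restrict each coordinate $u$ for which $x_u$ lies in a cell to that cell. The resulting relation is exposed. Its projection to a further coordinate is exposed and so contains a cell. Restrict that coordinate to this cell, and continue. For item 2, the projection of $X\cap\prod_u\tau_u$ to $u$ is an exposed subset of the cell $\tau_u$, and hence equals it. Item 3 holds because $\sh{X'}\neq\emptyset$ and $c$ is constant on products of cells. For item 4, let $\tau\in\sh X\bowtie\sh Y$. By item 2, the two restrictions of $\tau$ have witnesses in $X$ and in $Y$ with the same entry at the common coordinate. So $X\bowtie Y$ is non-empty, hence exposed, and $\tau$ lies in its shadow. The other inclusion is clear.
\end{proof}

\section{The Helly property}\label{sect:helly}

We keep the notation of Section~\ref{sect:cells}. \emph{Throughout this section we assume that $\bA$ does not pp-construct $K_3$.}

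\subsection{Shadows}

A \emph{pin} is a condition on tuples $\tau\in\cC^U$ of the form $\tau_u=a$, where $u\in U$ and $a\in\cC$. A set of conditions is \emph{pairwise satisfiable} in a set of tuples if any two of them, not necessarily distinct, hold for a common tuple of that set. The next lemma will reduce any obstruction to one with two cells in each coordinate.

\begin{lemma}\label{lem:edge}
Let $Z\subseteq W\subseteq\Omega$ be exposed sets with $\sh Z\ne\sh W$. Then there is an exposed set $E\subseteq W$ with $\sh E=\{a,o\}$, where $a\in\sh Z$ and $o\in\sh W\setminus\sh Z$.
\end{lemma}

\begin{proof}
For $b\in\sh W$, choose a unary reflexive function $\psi_b$ with $\Opt(\psi_b)=b$. For $a\in\sh W$, let $v_a:=(\psi_b(a))_{b\in\sh W}$. Consider the pointed rational polyhedron
\[\conv\{v_a\mid a\in\sh W\}+{\mathbb R}_{\ge0}^{\sh W}.\]
For small $\varepsilon>0$, the cell $a$ is the only minimiser of $\psi_a+\varepsilon\sum_b\psi_b$ in $\sh W$. Hence the points $v_a$ are distinct and are exactly the vertices. The vertices and bounded edges of a pointed polyhedron form a connected graph. So some edge joins $v_a$ and $v_o$ with $a\in\sh Z$ and $o\notin\sh Z$. This edge is the set of minimisers of a linear function with rational coefficients $w_b$, and these must be positive since the edge is bounded. Let $E$ be the set of minimisers of $\sum_bw_b\psi_b$ in $W$, and apply Lemma~\ref{lem:shadow}(3).
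\end{proof}

\begin{proposition}\label{prop:helly}
Let $X$ be exposed. Every set of pins that is pairwise satisfiable in $\sh X$ is satisfiable in $\sh X$.
\end{proposition}

\begin{proof}
Suppose not, and take an inclusion-minimal counterexample. It has at least three pins, and they concern distinct coordinates. Impose all but three of them on $X$, and project to the coordinates of those three. We obtain an exposed relation $R\subseteq\Omega^3$ and cells $o_1,o_2,o_3$ with the following property:
\begin{itemize}
\item[$(*)$] any two of the conditions $x_i\in o_i$ hold for some $x\in R$, but all three hold for no $x\in R$.
\end{itemize}
The sets
\begin{align*}
Z&:=\{z\mid \exists x\in o_1\ \exists y\in o_2\ R(x,y,z)\},\\
W&:=\{z\mid \exists x\in o_1\ \exists y\ R(x,y,z)\}\cap\{z\mid \exists x\ \exists y\in o_2\ R(x,y,z)\}
\end{align*}
are exposed, and $Z\subseteq W$. Both sets in the definition of $W$ are exposed and meet $o_3$, so $o_3\in\sh W\setminus\sh Z$. Let $E$, $a$, $o$ be as in Lemma~\ref{lem:edge}. Restrict the third coordinate of $R$ to $E$, replace $o_3$ by $o$, and put $a_3:=a$. Then $(*)$ still holds, because $a\subseteq Z$, $o\subseteq W$, and $o\cap Z=\emptyset$. We treat the second and the first coordinate in the same way. Afterwards $\sh R\subseteq\prod_i\{a_i,o_i\}$. By $(*)$ and Lemma~\ref{lem:shadow}(1), $\sh R$ omits $(o_1,o_2,o_3)$ and contains
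\begin{equation}\label{eq:three}
(a_1,o_2,o_3),\qquad(o_1,a_2,o_3),\qquad(o_1,o_2,a_3).
\end{equation}
Choose unary reflexive functions $\psi_i$ with $\Opt(\psi_i)=o_i$, shifted and scaled so that $\psi_i(o_i)=0$ and $\psi_i(a_i)=1$. Replace $R$ by the set of minimisers of $\sum_i\psi_i(x_i)$ in $R$. By Lemma~\ref{lem:shadow}(3), $\sh R$ now consists of the three triples in~\eqref{eq:three}.

The structure $\bB:=(A^n;R,o_1,o_2,o_3)$ is a pp-power of $\bA$. Let $\bB'$ be its substructure on the union of all cells. This union is preserved by $\Aut(\bA)$, so $\bB'$ is oligomorphic. By Lemma~\ref{lem:shadow}(2), Lemma~\ref{lem:oit} applies to $\bB'$ with $P_i=a_i$ and $O_i=o_i$. Hence $\bB'$ pp-constructs $K_3$.

To reach a contradiction, it remains to find a homomorphism from $\bB$ to $\bB'$. Elements outside $\Omega$ occur in no relation of $\bB$ and can be ignored. Consider a finite substructure with domain $U\subseteq\Omega$. Its homomorphisms to $\bB$ with values in $\Omega$ form a non-empty subset of $\Omega^U$ that is pp-definable from $R,o_1,o_2,o_3$. This subset is exposed and has a non-empty shadow, so the substructure has a homomorphism to $\bB'$. Compactness completes the proof.
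\end{proof}

\subsection{Fixed points}

A group $\Gamma$ acting on $U$ also acts on tuples indexed by $U$, via $(\gamma x)_{\gamma u}=x_u$. We show that for suitable groups every invariant exposed relation has a fixed tuple in its shadow. The relation itself need not have a fixed tuple.

\begin{proposition}\label{prop:fixed}
Let $p>|\cC|$ be a prime, let $\Gamma$ be a finite $p$-group acting on $U$, and let $X\subseteq\Omega^U$ be exposed and $\Gamma$-invariant. Then some tuple in $\sh X$ is fixed by $\Gamma$.
\end{proposition}

\begin{proof}
We may assume that $X$ is minimal among the exposed $\Gamma$-invariant relations. It suffices to show that $|\sh X|=1$. Suppose that $|\sh X|\ge2$.

For non-empty $S\subseteq U$, let $\approx_S$ be the least equivalence relation on $\sh X$ that relates any two tuples agreeing at some coordinate in $S$. It has at most $|\cC|$ classes. Let $u_1,\dots,u_L$ be an enumeration of $S$, repeated $|\sh X|$ times. Then $\tau\approx_S\tau'$ holds if and only if there are $\tau=\tau^0,\tau^1,\dots,\tau^L=\tau'$ in $\sh X$ such that $\tau^{t-1}$ and $\tau^t$ agree at $u_t$ for all $t$.

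To \emph{attach an $S$-tail} to a copy of $X$ means to glue on $L$ new copies of $X$, the $t$-th one to its predecessor at the coordinate $u_t$. The \emph{end} of the tail is the coordinate $u_1$ of the last copy. By Lemma~\ref{lem:shadow}(4), the shadow of the result is obtained by gluing copies of $\sh X$ in the same way. If the original copy carries $\tau\in\sh X$, then the possible values at the end are the $\tau'_{u_1}$ with $\tau'\approx_S\tau$. In particular, for $\rho\in\sh X$, pinning the end to $\rho_{u_1}$ expresses the condition $\tau\approx_S\rho$.

Since $|\sh X|\ge2$, there is a one-element set $S$ for which $\approx_S$ has at least two classes. From now on, let $S$ be an inclusion-maximal set for which $\approx_S$ has at least two classes. Choose $\rho\in\sh X$ and a unary reflexive $\psi$ with $\Opt(\psi)=\rho_{u_1}$. Define
\[g(\tau):=\min\{\psi(\tau'_{u_1})\mid\tau'\approx_S\tau\},\qquad G(\tau):=\sum_{\gamma\in\Gamma}g(\gamma^{-1}\tau).\]
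The function $g$ is constant on each class of $\approx_S$. It attains its minimum only on the class of $\rho$, so it is not constant on $\sh X$.

\emph{The function $G$ is constant on $\sh X$.} Take one copy of $X$, and attach for every $\gamma\in\Gamma$ a $\gamma S$-tail along $\gamma u_1,\dots,\gamma u_L$. Minimise the sum of the values of $\psi$ at the ends of the tails, and project the set of minimisers to the original copy. The result is an exposed subset of $X$. It is $\Gamma$-invariant because $\Gamma$ permutes the tails, so it equals $X$. By Lemma~\ref{lem:shadow}, its shadow is the set of minimisers of $G$.

\emph{The function $G$ is not constant on $\sh X$.} Let $S=S_1,\dots,S_k$ be the distinct images of $S$ under $\Gamma$. Write $S_\ell=\gamma_\ell S$ with $\gamma_1=1$, and put $g_\ell(\tau):=g(\gamma_\ell^{-1}\tau)$. Then $g_\ell$ is constant on the classes of $\approx_{S_\ell}$. The setwise stabiliser $\Gamma_S$ of $S$ permutes the classes of $\approx_S$. It is a $p$-group and there are fewer than $p$ classes, so it fixes each class. Therefore
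\[G=|\Gamma_S|\,(g+g_2+\dots+g_k).\]
It is thus enough to prove the following for $j=k$: there are $\tau,\tau'\in\sh X$ with $g(\tau)\ne g(\tau')$ and $\tau\approx_{S_\ell}\tau'$ for all $\ell$ with $2\le\ell\le j$. We use induction on $j$. The case $j=1$ has been shown above.

Let $j\ge2$, and let $\tau,\tau'$ be given for $j-1$. The set $S\cup S_j$ properly contains $S$, so $\approx_{S\cup S_j}$ has a single class. Hence there are $\tau=\omega^0,\dots,\omega^m=\tau'$ in $\sh X$ and $w_1,\dots,w_m\in S\cup S_j$ such that $\omega^{t-1}$ and $\omega^t$ agree at $w_t$. Glue $m+1$ copies of $X$ in a row at $w_1,\dots,w_m$. Denote the tuples of cells on these copies by $\xi^0,\dots,\xi^m$, and consider the conditions
\[\xi^0\approx_S\tau,\qquad \xi^m\approx_S\tau',\qquad \xi^t\approx_{S_\ell}\tau\quad(0\le t\le m,\ 2\le\ell<j).\]
The first two hold for $(\omega^0,\dots,\omega^m)$. All but the second hold for $(\tau,\dots,\tau)$, and all but the first hold for $(\tau',\dots,\tau')$. After attaching one tail for each condition, they become a pairwise satisfiable set of pins. By Proposition~\ref{prop:helly}, some $(\xi^0,\dots,\xi^m)$ satisfies all of them. As $g(\xi^0)\ne g(\xi^m)$, there is $t$ with $g(\xi^{t-1})\ne g(\xi^t)$. Then $w_t\notin S$, so $w_t\in S_j$ and $\xi^{t-1}\approx_{S_j}\xi^t$. The pair $\xi^{t-1},\xi^t$ completes the induction, and we have a contradiction.
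\end{proof}

\subsection{Covers and optimal labellings}\label{sect:covers}

Fix exposed equivalence relations $\eta_1,\dots,\eta_N$ on $\Omega$. For cells $a,b$ we write $a\sim_ib$ if $(a,b)\in\sh{\eta_i}$. By Lemma~\ref{lem:shadow}(2), every element of $a$ is then $\eta_i$-equivalent to an element of $b$.

\begin{definition}
A \emph{frame} is a finite non-empty directed multigraph $H$ whose edges have colours from $[N]$. A \emph{solution} of $H$ is a tuple $x\in\Omega^{V(H)}$ such that $(x_v,x_w)\in\eta_i$ whenever an edge of colour $i$ joins $v$ and $w$. A \emph{labelling} of $H$ is a tuple $\tau\in\cC^{V(H)}$ such that $\tau_v\sim_i\tau_w$ for all such edges. We write $\Sol(H)$ and $\Lab(H)$ for the sets of solutions and labellings.
\end{definition}

Constant tuples are solutions, so $\Sol(H)$ is exposed. Its shadow is contained in $\Lab(H)$, but Lemma~\ref{lem:shadow}(4) gives the converse only for frames without cycles. We now show that every labelling is realised by a solution of a suitable cover of $H$.

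Fix a prime $p>|\cC|$. For a frame $H$, let $H^+$ be the following frame with the vertex set $V(H)\times\F_p^{E(H)}$. For every edge $e$ from $v$ to $w$ and every $z\in\F_p^{E(H)}$, it has an edge $(e,z)$ of the same colour from $(v,z)$ to $(w,z+\delta_e)$. Here $\delta_e$ is the unit vector at $e$. Put
\[H_0:=H,\qquad H_{t+1}:=H_t^+,\qquad \tilde H:=H_{|V(H)|}.\]
Forgetting the second component maps $H_{t+1}$ onto $H_t$. We say that a vertex or an edge \emph{lies over} its images under these maps, and we let $\pi\colon\tilde H\to H$ be their composition. All fibres of $\pi$ on vertices have the same size.

Let $\Gamma_0$ be the trivial group. If $\Gamma_t$ acts on $H_t$, then $\Gamma_{t+1}:=\F_p^{E(H_t)}\rtimes\Gamma_t$ acts on the vertices of $H_{t+1}$ by $(y,\gamma)(v,z):=(\gamma v,y+\gamma z)$, and on the edges by the same formula. By induction, $\Gamma:=\Gamma_{|V(H)|}$ is a finite $p$-group that acts on $\tilde H$ by colour-preserving automorphisms, and its orbits on vertices are the fibres of $\pi$.

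\begin{lemma}\label{lem:lift}
If $\tau\in\Lab(H)$, then $\tau\circ\pi$ lies in the shadow of $\Sol(\tilde H)$.
\end{lemma}

\begin{proof}
Let $u,v\in V(\tilde H)$, and let $u_t,v_t$ be their images in $H_t$. By Proposition~\ref{prop:helly} and Lemma~\ref{lem:shadow}(1), it suffices to find $x\in\Sol(\tilde H)$ with $x_u\in\tau_{u_0}$ and $x_v\in\tau_{v_0}$. Walks may use edges in either direction. If no walk joins $u$ and $v$, we can take $x$ constant on each component. So assume that there is such a walk.

For $t=0,1,\dots$ we construct sets $U_t\subseteq V(H)$ and $W_t\subseteq V(H_t)$ with $|U_t|=t+1$ and $v_t\in W_t$ such that:
\begin{itemize}
\item[(a)] every walk from $u_t$ to $v_t$ in $H_t$ has a final segment that stays in $W_t$ and starts at a vertex lying over $U_t$;
\item[(b)] for every $q\in U_t$ there is $x\in\Sol(H_t)$ with $x_{u_t}\in\tau_{u_0}$ that is constant on $W_t$, with value in $\tau_q$.
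\end{itemize}
We stop as soon as $v_0\in U_t$, which happens for some $t<|V(H)|$. The solution given by (b) for $q=v_0$, pulled back to $\tilde H$, is then as required. We begin with $U_0:=\{u_0\}$ and $W_0:=V(H)$; a constant solution witnesses (b).

Suppose that $v_0\notin U_t$. Write $u_{t+1}=(u_t,z)$ and $v_{t+1}=(v_t,z')$. These vertices are joined by a walk, so $z'-z$ is the signed sum of the edges of a walk from $u_t$ to $v_t$. It is thus an $\F_p$-valued flow of value $1$ from $u_t$ to $v_t$. Every cut separating $u_t$ from $v_t$ contains an edge of its support, so the support contains a walk from $u_t$ to $v_t$. By (a), this walk has an edge $e$ with both ends in $W_t$, one lying over some $w\in U_t$ and the other over some $w'\notin U_t$. Let $i$ be the colour of $e$; then $\tau_w\sim_i\tau_{w'}$. Define
\[U_{t+1}:=U_t\cup\{w'\},\qquad W_{t+1}:=V(H_t)\times\{y\in\F_p^{E(H_t)}\mid y_e=z'_e\}.\]
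The set $W_{t+1}$ contains $v_{t+1}$, but not $u_{t+1}$ since $z_e\ne z'_e$. Every edge with exactly one end in $W_{t+1}$ lies over $e$. Considering the last step at which a walk enters $W_{t+1}$, we obtain (a).

To prove (b), let $q\in U_{t+1}$. If $q\in U_t$, take the solution $x\in\Sol(H_t)$ for $q$, let $s$ be its value on $W_t$, and put $s':=s$. If $q=w'$, take the solution $x$ for $w$, let $s\in\tau_w$ be its value on $W_t$, and choose $s'\in\tau_{w'}$ with $(s,s')\in\eta_i$. Pull $x$ back to $H_{t+1}$, and then change all values on $W_{t+1}$ to $s'$. The constraints of edges with no end or both ends in $W_{t+1}$ clearly hold. Every other edge lies over $e$, so it has colour $i$ and its ends have the values $s$ and $s'$. Thus we have a solution, and its value at $u_{t+1}$ is $x_{u_t}\in\tau_{u_0}$.
\end{proof}

We can now transfer the Helly property from shadows to labellings. This is the only result of this section that the algorithm needs. Given a separable cost $c$ on $\Omega^{V(H)}$, a labelling is \emph{optimal} if it minimises $c$ in $\Lab(H)$.

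\begin{proposition}\label{prop:labellings}
Let $H$ be a frame with a separable cost $c$. If a set of conditions of the form $\tau_v\sim_ia$, with $v\in V(H)$, $i\in[N]$, and $a\in\cC$, is pairwise satisfiable by optimal labellings, then some optimal labelling satisfies all of them.
\end{proposition}

\begin{proof}
For each condition $\tau_v\sim_ia$, add a new vertex of cost $0$, join it to $v$ by an edge of colour $i$, and pin it to $a$. This reduces the statement to the corresponding statement for pins.

Let $\tilde c$ be the separable cost on $\tilde H$ that gives each vertex the unary function of its image in $H$. Then $\tilde c(\tau\circ\pi)=d\cdot c(\tau)$, where $d$ is the size of the fibres of $\pi$. The set $X$ of minimisers of $\tilde c$ in $\Sol(\tilde H)$ is exposed and $\Gamma$-invariant. By Lemma~\ref{lem:shadow}(3), $\sh X$ is the set of minimisers of $\tilde c$ in the shadow of $\Sol(\tilde H)$. By Lemma~\ref{lem:lift}, the $\Gamma$-fixed tuples in that shadow are exactly the tuples $\tau\circ\pi$ with $\tau\in\Lab(H)$. By Proposition~\ref{prop:fixed}, one of them lies in $\sh X$. Consequently, a labelling $\tau$ is optimal if and only if $\tau\circ\pi\in\sh X$.

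Replace each pin at a vertex $v$ by the same pin at all vertices over $v$. The new pins are pairwise satisfiable in $\sh X$, hence satisfiable by Proposition~\ref{prop:helly}. Restricting the pinned coordinates of $X$ to their cells therefore gives a non-empty relation, which is exposed and $\Gamma$-invariant. By Proposition~\ref{prop:fixed}, its shadow contains a tuple $\tau\circ\pi$. Then $\tau$ is optimal and satisfies all the pins.
\end{proof}

\section{Oligomorphic VCSPs}\label{sect:main}

\subsection{A polynomial-time reduction}\label{sect:algo}

Let $\bA$ be an oligomorphic valued structure with a finite signature that does not pp-construct $K_3$. We write an instance with $n$ variables as
\[\phi(x)=\sum_{i=1}^NR_i(\pr_i(x)),\]
where $\pr_i\colon A^n\to A^{k_i}$ selects the arguments of the $i$-th summand, possibly with repetitions. Summands of arity $0$ are constants, so we may assume that $N\ge1$ and that all $k_i$ are positive. Let $F:=\Feas(\phi)$.

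\emph{Restricting the instance.} Call a minimal non-empty crisp member of $\clo$ of a given arity an \emph{atom}. Every non-empty crisp member of $\clo$ contains an atom, and it contains every atom that it meets. The image of an atom under $\pr_i$ is an atom: the preimage of a non-empty expressible subset of the image meets the atom, and hence contains it.

Suppose that $F\neq\emptyset$. Let $D_i$ be the smallest crisp member of $\clo$ that contains all atoms meeting $\pr_i(F)$. Then $D_i\subseteq\pr_i(F)$. Define
\[\Omega:=\{x\in F\mid\pr_i(x)\in D_i\text{ for all }i\in[N]\}.\]
Every atom contained in $F$ is contained in $\Omega$. So $\Omega$ is a non-empty crisp member of $\clo$, and Section~\ref{sect:helly} applies to it. Let $\eta_i$ be the kernel of $\pr_i$ on $\Omega$, which is exposed.

Let $T_i:=\cC(D_i)$ be the set of cells of $D_i$. It depends only on $\bA$ and $D_i$. Since $R_i$ is finite on $D_i$, it has a constant value $R_i(b)$ on each $b\in T_i$. For a cell $a\in\cC(\Omega)$ and $S\subseteq[N]$, write $a[i]:=\pr_i(a)$ and $a[S]:=(a[i])_{i\in S}$. Put
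\[\Sigma_S:=\{a[S]\mid a\in\cC(\Omega)\}.\]

\begin{lemma}\label{lem:local}
Suppose that $F\ne\emptyset$.
\begin{enumerate}
\item For all $a,a'\in\cC(\Omega)$ we have $a[i]\in T_i$, and $a\sim_ia'$ if and only if $a[i]=a'[i]$.
\item The minimum of $\phi$ equals the minimum of $\sum_iR_i(a[i])$ over $a\in\cC(\Omega)$.
\item A tuple $b\in\prod_{i\in S}T_i$ lies in $\Sigma_S$ if and only if some $x\in F$ satisfies $\pr_i(x)\in b_i$ for all $i\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
If an atom $\Delta$ meets $\pr_i(F)$, then $F\cap\pr_i^{-1}(\Delta)$ contains an atom and so meets $\Omega$. Thus $\pr_i(\Omega)$ meets $\Delta$ and hence contains it. It follows that $\pr_i(\Omega)=D_i$. A unary reflexive function on $D_i$ gives one on $\Omega$ by composition with $\pr_i$. A unary reflexive function on $\Omega$ gives one on $D_i$ by minimising over the fibres of $\pr_i$. Therefore images and preimages of exposed sets under $\pr_i\colon\Omega\to D_i$ are exposed.

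In particular, $a[i]$ is exposed and contains some $b\in T_i$. The preimage of $b$ meets $a$ and hence contains it, so $a[i]=b$. By definition, $a\sim_ia'$ means that $a[i]$ and $a'[i]$ intersect, and cells intersect only if they are equal. This proves item 1.

The relation $\Opt(\phi)$ contains an atom, so it meets $\Omega$. The restriction of $\phi$ to $\Omega$ is a unary reflexive function, so it attains its minimum on a cell. This proves item 2.

In item 3, one implication is clear. If the set of $x\in F$ described there is non-empty, then it contains an atom and so meets $\Omega$. Its intersection with $\Omega$ is exposed and contains a cell $a$. Then $a[S]=b$ by item 1.
\end{proof}

\emph{The linear program.} Let $\cS$ be the set of non-empty subsets of $[N]$ of size at most $3$. A feasible solution $\lambda$ of the program $\LP(\phi)$ consists of a probability distribution $\lambda_S$ on $\Sigma_S$ for each $S\in\cS$, such that $\lambda_{S'}$ is the marginal of $\lambda_S$ whenever $S'\subseteq S$. The objective is to minimise
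\[\val(\lambda):=\sum_{i=1}^N\ \sum_{b\in\Sigma_{\{i\}}}\lambda_{\{i\}}(b)\,R_i(b).\]

\begin{lemma}\label{lem:lp}
If $F\ne\emptyset$, then the optimum of $\LP(\phi)$ equals the minimum of~$\phi$.
\end{lemma}

\begin{proof}
Every $a\in\cC(\Omega)$ gives a feasible solution $\lambda^a$ in which $\lambda^a_S$ is concentrated on $a[S]$. By Lemma~\ref{lem:local}(2), we have to show that some $\lambda^a$ is optimal.

We first encode an optimal solution in a frame. Let $\lambda$ be a rational optimal solution, and let $m$ be a common denominator of its entries. For $S\in\cS$, choose a list $b^S_1,\dots,b^S_m$ in which each $b\in\Sigma_S$ occurs $m\lambda_S(b)$ times. For $S'\subsetneq S$ in $\cS$, there is then $\kappa_{S,S'}\in\Sym([m])$ such that $b^S_t$ restricts to $b^{S'}_{\kappa_{S,S'}(t)}$ for all $t$. Let $H$ be the frame on $\cS\times\Sym([m])$ that has, for all $S'\subsetneq S$, all $\sigma$, and all $i\in S'$, an edge of colour $i$ from $(S,\sigma)$ to $(S',\kappa_{S,S'}\sigma)$. Let $c$ be the separable cost that assigns $R_i\circ\pr_i$ to each vertex $(\{i\},\sigma)$, and $0$ to all other vertices.

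Let $\tau$ be a labelling of $H$. The distributions of $\tau_{(S,\sigma)}[S]$ for uniformly random $\sigma$ form a feasible solution of $\LP(\phi)$ of value $c(\tau)/m!$. The solution $\lambda$ itself arises in this way: choose $\tau_{(S,\sigma)}$ so that $\tau_{(S,\sigma)}[S]=b^S_{\sigma(1)}$. Hence optimal labellings give optimal solutions of $\LP(\phi)$. Define
\[Z_S:=\{\tau_{(S,\sigma)}[S]\mid\tau\text{ is an optimal labelling of }H\}.\]
This non-empty set does not depend on $\sigma$, because multiplying all second components on the right by a fixed permutation is an automorphism of $H$ that preserves $c$. It follows that
\begin{itemize}
\item[(i)] $Z_{S'}$ is the projection of $Z_S$ whenever $S'\subseteq S$, and
\item[(ii)] each element of $Z_S$ has positive probability in some optimal solution of $\LP(\phi)$.
\end{itemize}

For $I\subseteq[N]$, call $b\in\prod_{i\in I}T_i$ \emph{good} if $b|_S\in Z_S$ for all $S\in\cS$ with $S\subseteq I$. We claim that a good tuple $b$ on $I$ extends to a good tuple on $I\cup\{j\}$, for every $j\notin I$. For each $S\in\cS$ with $j\in S\subseteq I\cup\{j\}$, take a separate copy $H_S$ of $H$ with its cost, and let $v_S$ be the vertex $(S,\mathrm{id})$ of this copy. Join the vertices $v_S$ to each other by edges of colour $j$, and call the resulting frame $H'$. By (i), for every $d\in Z_{\{j\}}$ each $H_S$ has an optimal labelling with $\tau_{v_S}[j]=d$. Thus a labelling of $H'$ is optimal if and only if it is optimal on every copy. Consider the conditions
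\[\tau_{v_S}[i]=b_i\qquad(i\in S\setminus\{j\}).\]
By Lemma~\ref{lem:local}(1), they have the form required in Proposition~\ref{prop:labellings}. Take two of them, given by $(S,i)$ and $(S',i')$. By (i), $b|_{\{i,i'\}}$ extends to some $b'\in Z_{\{i,i',j\}}$; let $d:=b'_j$. If $S=S'$, then $b'$ extends to an element of $Z_S$. If $S\neq S'$, then $(b_i,d)$ extends to an element of $Z_S$, and $(b_{i'},d)$ extends to an element of $Z_{S'}$. Choose optimal labellings that realise these elements at $v_S$ and $v_{S'}$. On each remaining copy $H_{S''}$, choose an optimal labelling with $\tau_{v_{S''}}[j]=d$. This shows that the conditions are pairwise satisfiable by optimal labellings of $H'$. By Proposition~\ref{prop:labellings}, one optimal labelling $\tau$ satisfies all of them. Taking $b_j$ to be the common value of the $\tau_{v_S}[j]$ proves the claim.

Starting from the empty tuple, we obtain a good tuple $b$ on $[N]$. The conditions $a[i]=b_i$ on a cell $a$ are pairwise satisfiable, since $Z_S\subseteq\Sigma_S$. Proposition~\ref{prop:labellings}, applied to a single vertex of cost $0$, gives a cell $a$ that satisfies all of them. By (ii) and averaging, there is an optimal solution $\lambda^*$ with $\lambda^*_S(a[S])>0$ for all $S\in\cS$. For small $\varepsilon>0$, the family $(\lambda^*-\varepsilon\lambda^a)/(1-\varepsilon)$ is feasible. Its value is at least $\val(\lambda^*)$, which means that $\val(\lambda^a)\le\val(\lambda^*)$.
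\end{proof}

\begin{algorithm}[t!]
\caption{\label{algo:main} Solving $\VCSP(\bA)$ with an oracle for $\CSP(\bA^\circ)$.}
\KwIn{A sum $\phi=\sum_{i=1}^NR_i\circ\pr_i$ and a threshold $u$}
\KwOut{\emph{true} or \emph{false}}
\If{the oracle reports that $F=\Feas(\phi)$ is empty}{\Return \emph{false}}
\For{$i\in[N]$}{
ask for each atom $\Delta$ of arity $k_i$ whether $F\cap\pr_i^{-1}(\Delta)\neq\emptyset$\;
look up $D_i$, $T_i$, and the values $R_i(b)$ for $b\in T_i$\;}
\For{$S\in\cS$ and $b\in\prod_{i\in S}T_i$}{
put $b$ into $\Sigma_S$ if the oracle reports $F\cap\bigcap_{i\in S}\pr_i^{-1}(b_i)\neq\emptyset$\;}
\Return whether the optimum of $\LP(\phi)$ is at most $u$\;
\end{algorithm}

\subsection{Classification}

We are ready for the main theorem. The dichotomies follow from it.

\begin{theorem}\label{thm:main}
Let $\bA$ be a valued structure with a finite signature and an oligomorphic automorphism group. Then exactly one of the following holds.
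\begin{enumerate}
\item $\bA$ pp-constructs $K_3$. In this case, $\VCSP(\bA)$ is NP-hard.
\item Neither $\bA$ nor $\bA^\circ$ pp-constructs $K_3$. In this case, $\VCSP(\bA)$ and $\CSP(\bA^\circ)$ are equivalent under polynomial-time Turing reductions.
\end{enumerate}
\end{theorem}

\begin{proof}
The hardness in item 1 is Lemma~\ref{lem:known}(2). Suppose that $\bA$ does not pp-construct $K_3$. Then neither does its pp-power $\bA^\circ$, and $\CSP(\bA^\circ)$ reduces to $\VCSP(\bA)$ by Lemma~\ref{lem:known}(1).

For the converse reduction we use Algorithm~\ref{algo:main}, which is correct by Lemmas~\ref{lem:local} and~\ref{lem:lp}. The relations $\Feas(R_i)$, the atoms of arity $k_i$, and the members of $T_i$ are all relations of $\bA^\circ$. So each question to the oracle is an instance of $\CSP(\bA^\circ)$. The data looked up depend only on $R_i$ and on a set of atoms of arity $k_i$; they form a finite table that depends only on $\bA$. The sets $T_i$ have bounded size. Hence there are $O(N^3)$ questions, and $\LP(\phi)$ has $O(N^3)$ variables and constraints and can be solved in polynomial time.
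\end{proof}

We say that the \emph{tractability conjecture holds over} an oligomorphic relational structure $\bB$ if $\CSP(\bB')$ is in P for every relational structure $\bB'$ with a finite signature that satisfies $\Aut(\bB)\subseteq\Aut(\bB')$ and does not pp-construct $K_3$. The Bodirsky--Pinsker conjecture asserts this for all finitely bounded homogeneous $\bB$. Conjecture~9.3 of~\cite{BSL} asserts that $\VCSP(\bA)$ is in P whenever $\bA$ has a finite signature, has the same automorphism group as a reduct of such a structure $\bB$, and does not pp-construct $K_3$.

\begin{corollary}\label{cor:transfer}
Suppose that the tractability conjecture holds over $\bB$, and let $\bA$ be a valued structure with a finite signature and $\Aut(\bB)\subseteq\Aut(\bA)$. If $\bA$ does not pp-construct $K_3$, then $\VCSP(\bA)$ is in P. In particular, \cite[Conjecture~9.3]{BSL} is equivalent to the Bodirsky--Pinsker conjecture.
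\end{corollary}

\begin{proof}
We have $\Aut(\bB)\subseteq\Aut(\bA)\subseteq\Aut(\bA^\circ)$, so the first statement follows from Theorem~\ref{thm:main}. It shows that the Bodirsky--Pinsker conjecture implies the valued conjecture. Conversely, the former is the special case of the latter for relational structures.
\end{proof}

The next corollary contains the dichotomy for temporal VCSPs from~\cite{BBS}. It also gives a positive answer to both parts of the question about the random graph at the end of that article.

\begin{corollary}\label{cor:concrete}
Let $\bB$ be $(\Q;<)$, a countably infinite homogeneous graph (for example, the random graph), the random tournament, the random partial order, the homogeneous binary branching C-relation, or a structure with finitely many unary relations and no other relations. Let $\bA$ be a valued structure with a finite signature and $\Aut(\bB)\subseteq\Aut(\bA)$. If $\bA$ pp-constructs $K_3$, then $\VCSP(\bA)$ is NP-complete. Otherwise, $\VCSP(\bA)$ is in P.
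\end{corollary}

\begin{proof}
These structures $\bB$ are finitely bounded and homogeneous, so $\VCSP(\bA)$ is in NP. The tractability conjecture holds over $(\Q;<)$ by~\cite{BK} and~\cite[Theorem~12.0.1]{Book}, over homogeneous graphs by~\cite{BP,BMPP}, over the random tournament by~\cite{MP}, over the random partial order by~\cite{KP}, over the C-relation by~\cite{BJP}, and over unary structures by~\cite{BM}. Some of these articles describe the hard cases by pp-interpretations with parameters in the model-complete core; such interpretations yield pp-constructions~\cite{wonderland}. Now apply Theorem~\ref{thm:main} and Corollary~\ref{cor:transfer}.
\end{proof}

For finite-valued structures the oracle can be removed, so that no classification of CSPs is needed.

\begin{corollary}\label{cor:finite-valued}
Let $\bA$ be a finite-valued structure with a finite signature and an oligomorphic automorphism group. If $\bA$ pp-constructs $K_3$, then $\VCSP(\bA)$ is NP-hard. Otherwise, $\VCSP(\bA)$ is in P.
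\end{corollary}

\begin{proof}
Only the second statement needs a proof. We reject instances that contain the empty relation, and remove crisp equalities by identifying variables. Then $F=A^n$. Each question in Algorithm~\ref{algo:main} now concerns a conjunction of at most three atomic formulas over $\bA^\circ$. Up to renaming variables, there are finitely many such conjunctions, and the answers can be stored in a table.
\end{proof}

A \emph{conjunctive query} is an existentially quantified conjunction of atomic formulas without free variables, and a \emph{union} of such queries is a finite disjunction. A \emph{bag database} is a finite relational structure whose tuples have multiplicities. Its \emph{resilience} with respect to a fixed union $\mu$ is the least number of tuples, counted with multiplicity, whose removal makes $\mu$ false. The \emph{resilience problem} for $\mu$ asks whether this number is at most a given threshold.

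\begin{corollary}\label{cor:resilience}
For every union $\mu$ of conjunctive queries, the resilience problem for $\mu$ on bag databases is in P or NP-complete.
\end{corollary}

\begin{proof}
The problem is clearly in NP. Suppose first that all queries in $\mu$ are connected. By~\cite[Theorem~8.12]{BSL}, which builds on~\cite{CSS}, there is an oligomorphic relational structure $\bB_\mu$ such that a finite structure has a homomorphism to $\bB_\mu$ if and only if it does not satisfy $\mu$. Replace each relation of $\bB_\mu$ by the function that is $0$ on it and $1$ elsewhere. The VCSP of the resulting finite-valued structure is polynomial-time equivalent to the resilience problem for $\mu$~\cite[Proposition~8.14]{BSL}. So Corollary~\ref{cor:finite-valued} applies.

The general case reduces to the connected one, as in~\cite[Lemma~8.5]{BSL}. By distributivity, $\mu$ is equivalent on finite structures to a conjunction $\mu_1\wedge\dots\wedge\mu_k$ of unions of connected queries. Choose $k$ minimal; we may assume that $k\ge2$. The resilience for $\mu$ is the minimum of the resiliences for the $\mu_j$. If all $k$ problems are in P, we are done. Otherwise one of them, say that for $\mu_1$, is NP-hard. By the minimality of $k$, some finite database $\bD$ satisfies $\mu_2,\dots,\mu_k$ but not $\mu_1$. Given a database and a threshold $u$, add a disjoint copy of $\bD$ in which every tuple has multiplicity $u+1$. By connectedness this does not change the resilience for $\mu_1$, and the resilience for every other $\mu_j$ now exceeds $u$. This reduces the problem for $\mu_1$ to the problem for $\mu$.
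\end{proof}

\section{Future work}\label{sect:future}

By Corollary~\ref{cor:transfer}, what remains of the dichotomy conjecture for VCSPs is a problem about classical CSPs. Two other issues are left open. First, Algorithm~\ref{algo:main} uses finite tables that exist for every $\bA$, but we have not shown how to compute them, or how to decide which case of Theorem~\ref{thm:main} applies. For temporal valued structures the latter is decidable~\cite{BBS}.

\begin{question}
Is it decidable, given a union $\mu$ of connected conjunctive queries, whether the finite-valued structure in the proof of Corollary~\ref{cor:resilience} pp-constructs $K_3$?
\end{question}

Second, our hardness gadgets repeat summands. The polynomial-time cases of Corollary~\ref{cor:resilience} therefore carry over to databases without multiplicities, but the hard cases need not; the two settings can differ in complexity~\cite{MG}.

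\begin{question}
Is the resilience problem of every union of conjunctive queries in P or NP-complete under set semantics?
\end{question}

\end{document}
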